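# The nonlinear mean ergodic theorem holds in every uniformly convex Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cesàro means of a nonexpansive self-map of a bounded closed convex subset of a uniformly convex Banach space converge weakly to a fixed point. Earlier theorems needed a Fréchet differentiable norm, Opial's condition, or the Kadec–Klee property of the dual. We also remove these hypotheses from the weak convergence theorems for the Krasnosel'skii–Mann iteration, the proximal point algorithm and amenable semigroups. The proof is finitary and gives a uniform bound on the number of weak ε-fluctuations of the means. In Hilbert space we determine the exact order, $\varepsilon^{-2}$.

## 1. Introduction

Throughout, $X$ is a real uniformly convex Banach space and $C\subset X$ is nonempty, bounded, closed and convex. For $T:C\to C$ and $x\in C$ put
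$$A_{n,k}=\frac1n\sum_{s=k}^{k+n-1}T^sx,\qquad A_n=A_{n,0}.$$

### Previous results

Baillon [2] proved that if $T$ is nonexpansive and $X$ is a Hilbert space, then $A_n$ converges weakly to a fixed point of $T$. The theorem was extended to uniformly convex $X$ under each of the following additional hypotheses:

1. The norm is Fréchet differentiable (Bruck [4] and Reich [18], 1979).
2. $X$ satisfies Opial's condition (Hirano [10]).
3. $X^*$ has the Kadec–Klee property (Kaczor, Kuczumow and Reich [12]; see also [8]). This is weaker than hypothesis 1.

Under hypothesis 1 there are versions for asymptotically nonexpansive maps [19] and for amenable semigroups [15]. Weak convergence of the Krasnosel'skii–Mann iteration is known under the same three hypotheses [18, 17, 8]. Recent treatments such as [3, 20] still assume Opial's condition.

With uniform convexity alone, Bruck [5] showed that all weak cluster points of $(A_n)$ are fixed. To my knowledge, whether there is only one cluster point has remained open, both for the means and for the Krasnosel'skii–Mann iterates.

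The three hypotheses can fail together. Give $\mathbb R\oplus L^4[0,1]$ the uniformly convex norm
$$\|(s,y)\|^2=(|s|+\|y\|_4)^2+s^2+\|y\|_4^2 .$$
This space contains $L^4$ isometrically, so it fails hypothesis 2. The norming functionals of $(1,0)$ form an infinite-dimensional ball, so it fails hypotheses 1 and 3. Renorming does not help, since nonexpansiveness depends on the norm.

On the quantitative side, Kohlenbach [13] obtained a rate of metastability for Baillon's theorem in Hilbert space. Freund and Kohlenbach [7] obtained one in uniformly convex spaces for asymptotically isometric orbits. Bounds on the number of fluctuations, which are stronger than rates of metastability, are known for linear $T$ [11, 1].

### New results

**Theorem A.** Let $T:C\to C$ be nonexpansive or, more generally, continuous with
$$\limsup_{n\to\infty}\ \sup_{u,v\in C}\big(\|T^nu-T^nv\|-\|u-v\|\big)\le0 .$$
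For each $x\in C$ there is a fixed point $p$ of $T$ such that $A_{n,k}\to p$ weakly as $n\to\infty$, uniformly in $k$. If also $T^{n+1}x-T^nx\to0$ weakly, then $T^nx\to p$ weakly.

Call a net $(\lambda_\beta)$ of finitely supported probability measures on a semigroup $S$ *asymptotically invariant* if
$$\|s\lambda_\beta-\lambda_\beta\|_1+\|\lambda_\beta s-\lambda_\beta\|_1\to0\qquad\text{for all }s\in S .$$
Such nets exist exactly when $S$ is amenable [6], in particular when $S$ is commutative.

**Theorem B.** Let $x\in C$.

(a) Let an amenable semigroup $S$ act on $C$ by nonexpansive maps $T_s$. There is a common fixed point $p$ such that $\sum_s\lambda_\beta(s)T_sx\to p$ weakly for every asymptotically invariant net.

(b) If $(T_s)_{s\ge0}$ is a strongly continuous semigroup of nonexpansive self-maps of $C$, then $\theta^{-1}\int_a^{a+\theta}T_sx\,ds$ converges weakly to a common fixed point as $\theta\to\infty$, uniformly in $a\ge0$.

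**Theorem C.** Let $T_n:C\to C$ be nonexpansive, and let $(x_n)\subset C$ satisfy
$$\sum_n\|x_{n+1}-T_nx_n\|<\infty,\qquad \lim_{n\to\infty}\|T_kx_n-x_n\|=0\quad\text{for each }k .$$
Then $(x_n)$ converges weakly to a common fixed point of the $T_k$. In particular:

(a) If $T:C\to C$ is nonexpansive, $c_n\in[0,1]$ and $\sum c_n(1-c_n)=\infty$, then $x_{n+1}=(1-c_n)x_n+c_nTx_n$ converges weakly to a fixed point of $T$.

(b) If $B\subset X\times X$ is m-accretive and has a zero, $r_n>0$ and $\limsup r_n>0$, then $x_{n+1}=(\mathrm{Id}+r_nB)^{-1}x_n$ converges weakly to a zero of $B$.

For nonexpansive maps, boundedness of $C$ can be replaced by the existence of a common fixed point: intersect $C$ with a large ball centred at that point.

A real sequence $(\xi_n)$ *has $J$ $\varepsilon$-fluctuations* if there are indices $a_1<b_1\le a_2<b_2\le\dots\le a_J<b_J$ with $|\xi_{b_l}-\xi_{a_l}|\ge\varepsilon$ for all $l$.

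**Theorem D.** Let $T$ be nonexpansive, $\operatorname{diam}C\le1$, $\varepsilon\in(0,1]$, and $f\in X^*$ with $\|f\|\le1$. Suppose $(f(A_n))_n$ has $J$ $\varepsilon$-fluctuations.

(a) $J$ is bounded by an explicit number depending only on $\varepsilon$ and a modulus of convexity of $X$. For a modulus of power type, $J\le\exp\exp(c\,\varepsilon^{-c})$, where $c$ depends only on the modulus.

(b) In Hilbert space, $J\le7\varepsilon^{-2}$. Conversely, for every $J\ge1$ there is a Hilbert space example with $\varepsilon^{-2}=8J+4$.

A bound $J_0$ on $J$ gives a rate of metastability. Given $g:\mathbb N\to\mathbb N$, put $n_0=1$ and $n_{j+1}=n_j+g(n_j)$. Then $f(A_n)$ oscillates by less than $\varepsilon$ on $[n_j,n_j+g(n_j)]$ for some $j\le J_0$.

### Method

We use the idea with which Kohlenbach and Leuştean [14] analysed Halpern's iteration. They replace a Banach limit by averages over finite windows. They also replace the limiting fixed point by an approximate fixed point taken far enough along a sequence.

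The classical proofs [4, 18] show that $\|\lambda x_n+(1-\lambda)q-p\|$ is almost decreasing in $n$ for fixed points $p,q$. They then differentiate at $\lambda=0$, which is where smoothness enters. We observe that the monotonicity persists when $p$ and $q$ are replaced by averages of points from much later windows. We can therefore keep $\lambda=1/K$ and use the monotonicity $K$ times. Starting from a $K$-term average near one cluster point, we exchange its terms, earliest first, for approximations of another cluster point. The distance to the first cluster point hardly increases, so the two must coincide.

## 2. Three consequences of uniform convexity

By scaling, **assume from now on that $\operatorname{diam}C\le1$**. All random variables take finitely many values.

Fix a modulus $\delta:(0,1]\to(0,1]$, so that $\|u\|,\|v\|\le1$ and $\|u-v\|\ge s$ imply $\|\frac{u+v}2\|\le1-\delta(s)$. Rescaling gives
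$$\|u\|,\|v\|\le r\le1,\quad\|u-v\|\ge s\quad\Longrightarrow\quad r\ge \tfrac s2\ \text{ and }\ \big\|\tfrac{u+v}2\big\|\le r(1-\delta(s)).\tag{1}$$
Put
$$G(u,v)=\tfrac12\|u\|^2+\tfrac12\|v\|^2-\big\|\tfrac{u+v}2\big\|^2\ge0,\qquad \kappa(s)=\tfrac18s^2\delta(s)^2,\qquad\kappa_0=\kappa(\tfrac12).$$
Then
$$\|u\|,\|v\|\le1,\quad\|u-v\|\ge s\quad\Longrightarrow\quad G(u,v)\ge\kappa(s).\tag{2}$$
Indeed, let $a=\|u\|\ge b=\|v\|$ and $c=\|\frac{u+v}2\|\le\frac{a+b}2$. Then
$$G(u,v)\ge\big(\tfrac{a-b}2\big)^2+\big(\tfrac{a+b}2-c\big)^2\ge\tfrac12(a-c)^2,$$
and $a-c\ge s\delta(s)/2$ by (1).

The first two lemmas are elementary forms of the type and martingale cotype inequalities associated with Beck, James and Pisier.

**Lemma 1.** If $K=2^\ell$ and $Z_1,\dots,Z_K$ are independent random points of $C$, then
$$\mathbb E\Big\|\frac1K\sum_{r=1}^K(Z_r-\mathbb EZ_r)\Big\|^2\le(1-\kappa_0/8)^\ell .$$

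*Proof.* Let $u,v\in X$ and $a=\max(\|u\|,\|v\|)$. Either $\|u-v\|\le a/2$, or (2) gives $G(u,v)\ge\kappa_0a^2\ge\kappa_0\|u-v\|^2/4$. Hence
$$\|u-v\|^2\le\tfrac14(\|u\|^2+\|v\|^2)+4G(u,v)/\kappa_0 .$$
Let $U,V$ be independent with mean zero, and put $w=\frac12(\mathbb E\|U\|^2+\mathbb E\|V\|^2)$. By Jensen's inequality,
$$w\le\mathbb E\|U-V\|^2\le w/2+4\,\mathbb EG(U,V)/\kappa_0 .$$
Thus $\mathbb E\|\frac{U+V}2\|^2=w-\mathbb EG(U,V)\le(1-\kappa_0/8)w$. Now induct on $\ell$. ∎

For a finite set $I$ of indices, write $u_I=|I|^{-1}\sum_{l\in I}u_l$.

**Lemma 2.** Let $t\in(0,1]$, and let $b\ge2$ and $h\ge1/(t\kappa(t))$ be integers. Let $u_l,v_l\in C$ for $1\le l\le b^h$. There is an interval $I\subset\{1,\dots,b^h\}$, divided into consecutive intervals $I_1,\dots,I_b$ of equal size, such that
$$\frac1b\sum_{r=1}^b\big(\|u_{I_r}-u_I\|+\|v_{I_r}-v_I\|\big)\le4t .$$

*Proof.* Translate so that $0\in C$. By (2), $\|u-v\|\le t+2G(u,v)/\kappa(t)$ on $C$. For any interval $I$ divided into $b$ equal parts, convexity of $\|\cdot\|^2$ gives
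$$\frac1b\sum_rG(u_{I_r},u_I)\le\frac12\Big(\frac1b\sum_r\|u_{I_r}\|^2-\|u_I\|^2\Big),$$
and likewise for $v$. With $e(I)=\|u_I\|^2+\|v_I\|^2\in[0,2]$, the quantity in the lemma is therefore at most
$$2t+\frac1{\kappa(t)}\Big(\frac1b\sum_re(I_r)-e(I)\Big).$$
Average this over the intervals at one level of the $b$-adic subdivision, and then over the levels $0,\dots,h-1$. The sum over levels telescopes, so the average is at most $2t+2/(h\kappa(t))\le4t$. ∎

Call $R:C\to C$ *$\sigma$-nonexpansive* if $\|Ru-Rv\|\le\|u-v\|+\sigma$ for all $u,v\in C$. Put $\gamma(s)=\frac s{12}\delta(\frac s3)$, and let $\gamma^k$ be its $k$-th iterate. The next lemma is Bruck's [4, 5], with an additive error allowed.

**Lemma 3.** Let $\eta\in(0,1]$ and $0\le\sigma\le\gamma^{n-1}(\eta)$. Let $R$ be $\sigma$-nonexpansive, and let $y_1,\dots,y_n\in C$ satisfy $\|Ry_i-Ry_j\|\ge\|y_i-y_j\|-\sigma$ for all $i,j$. Then, for every probability vector $(\lambda_i)$,
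$$\Big\|R\Big(\sum\lambda_iy_i\Big)-\sum\lambda_iRy_i\Big\|\le\eta .$$

*Proof.* We first show that for two points $u,v$ and $\sigma\le\gamma(s)$ the error is at most $s/3$. Put
$$z=(1-\lambda)u+\lambda v,\qquad d=\|u-v\|,\qquad a=Rz-Ru,\qquad b=Rv-Rz .$$
Then $\|a\|\le\lambda d+\sigma$ and $\|b\|\le(1-\lambda)d+\sigma$. So $(1-\lambda)a$ and $\lambda b$ both have norm at most $r=\lambda(1-\lambda)d+\sigma\le1$. Moreover,
$$\|(1-\lambda)a+\lambda b\|\ge\|a+b\|-\lambda\|a\|-(1-\lambda)\|b\|\ge2r-4\sigma .$$
The error equals $\|(1-\lambda)a-\lambda b\|$. If it exceeded $s/3$, then $r>s/6$, and (1) would give $2\sigma\ge r\delta(s/3)>2\gamma(s)$, a contradiction.

We now prove by induction on $n$ that the error is at most $\frac13\sum_{k=0}^{n-2}\gamma^k(\eta)$. This suffices, since $\gamma(s)\le s/12$. The cases $n=1$ and $\lambda_n=1$ are trivial. Otherwise put $s=\gamma^{n-2}(\eta)$ and $z_i=(1-\lambda_n)y_i+\lambda_ny_n$ for $i<n$.

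By the two-point case, $Rz_i$ is within $s/3$ of $(1-\lambda_n)Ry_i+\lambda_nRy_n$. Hence
$$\|Rz_i-Rz_j\|\ge\|z_i-z_j\|-\sigma-2s/3\ge\|z_i-z_j\|-s .$$
Apply the induction hypothesis to the $z_i$, with weights $\lambda_i/(1-\lambda_n)$ and with $s$ in place of $\sigma$. Adding the error $s/3$ completes the induction. ∎

## 3. A finite non-oscillation theorem

For $\varepsilon\in(0,1]$, put $t=\varepsilon/80$. Let $K=2^\ell$, where $\ell$ is least with $(1-\kappa_0/8)^\ell\le t^2$. Define
$$\eta=\frac tK,\qquad\sigma=\gamma^{3K}(\eta),\qquad\tau=\frac{\eta\sigma}{45K^2},$$
$$h=\Big\lceil\frac1{t\kappa(t)}\Big\rceil,\qquad N=2(4K)^h,\qquad M=\lceil1/\tau\rceil+2,\qquad L=M^N+1 .$$
These numbers depend only on $\varepsilon$ and $\delta$. Note that $\tau\le\sigma\le\eta\le t$ and $(3K+1)\tau\le\eta$.

A *measure* on $C$ will mean a finitely supported probability measure. Write $m(\mu)$ for the barycentre of $\mu$ and $R\mu$ for its image under $R$. Put
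$$W(\mu,\nu)=\sup\Big\{\Big|\int\varphi\,d\mu-\int\varphi\,d\nu\Big|:\ \varphi:C\to\mathbb R\text{ is 1-Lipschitz}\Big\}.$$
Then $W$ is jointly convex and $\|m(\mu)-m(\nu)\|\le W(\mu,\nu)$.

**Definition.** Let $\mu_1,\mu_2,\dots$ be finitely many measures on $C$, and let $Y_1,Y_2,\dots$ be independent with these laws. The measures form a *$\tau$-chain* if for each $i<j$ there is a random $\tau$-nonexpansive map $R_{ij}:C\to C$, independent of $(Y_k)_k$, such that:

* **(i)** the law of $R_{ij}Y_i$ is within $W$-distance $\tau$ of $\mu_j$;
* **(ii)** $W(R\mu_k,\mu_k)\le\tau$ for every $k>j$ and every value $R$ of $R_{ij}$.

A subsequence of a $\tau$-chain is a $\tau$-chain. A chain *$\varepsilon$-alternates* if there are $\alpha\in\mathbb R$ and $f\in X^*$ with $\|f\|\le1$ such that $f(m(\mu_i))\le\alpha$ for odd $i$ and $f(m(\mu_i))\ge\alpha+\varepsilon$ for even $i$.

**Proposition 4.** No $\tau$-chain of length $L$ $\varepsilon$-alternates.

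We need an averaged form of Lemma 3.

**Lemma 5.** Let $n\le3K$. Let $Z_1,\dots,Z_n$ be random points of $C$ and $R$ a random $\tau$-nonexpansive map such that
$$\mathbb E\|RZ_i-RZ_j\|\ge\mathbb E\|Z_i-Z_j\|-9\tau\qquad(i<j).$$
Then $\mathbb E\|R(\sum\lambda_iZ_i)-\sum\lambda_iRZ_i\|\le2\eta$ for every probability vector $(\lambda_i)$.

*Proof.* Each variable $\|Z_i-Z_j\|-\|RZ_i-RZ_j\|+\tau$ is nonnegative and has mean at most $10\tau$. By Markov's inequality, the probability that one of them exceeds $\sigma$ is at most $\binom n2 10\tau/\sigma\le\eta$. On this event the norm in the conclusion is at most $1$. Off it, the norm is at most $\eta$ by Lemma 3. ∎

*Proof of Proposition 4.* Suppose that such a chain $\varepsilon$-alternates, with functional $f$.

**Step 1: transfer.** Let $i<j<k_2<\dots<k_n$ and $R=R_{ij}$. Suppose $\Psi:C^n\to\mathbb R$ is 1-Lipschitz in each variable and depends on only $n'$ of its variables. Then
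$$\big|\mathbb E\Psi(RY_i,RY_{k_2},\dots,RY_{k_n})-\mathbb E\Psi(Y_j,Y_{k_2},\dots,Y_{k_n})\big|\le n'\tau.\tag{3}$$
To see this, condition on $R$. The arguments are then independent, so (ii) lets us replace each $RY_{k_l}$ by $Y_{k_l}$ in turn. Remove the conditioning. Now $RY_i$ is independent of the other arguments, so (i) lets us replace it by $Y_j$. Each replacement costs at most $\tau$, and costs nothing if $\Psi$ ignores that variable.

Put $d(i,k)=\mathbb E\|Y_i-Y_k\|\in[0,1]$. Since $R$ is $\tau$-nonexpansive, (3) gives
$$d(j,k)\le d(i,k)+3\tau\qquad(i\le j<k).\tag{4}$$

**Step 2: stabilizing the distances.** We pass to an $\varepsilon$-alternating subchain of length $N$ on which
$$d(i,k)\le d(j,k)+7\tau\qquad(i<j<k).\tag{5}$$
Choose its indices $k_N>\dots>k_1$ backwards, starting from the integer interval $D_N=[1,1+M^N]$.

Given $D_r=[a,a+M^r]$ with $r\ge1$, let $k_r$ be whichever of its last two elements has the parity of $r$. The points $a_s=a+sM^{r-1}$, $0\le s\le M-2$, all precede $k_r$. By telescoping, some $s<M-2$ satisfies
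$$d(a_s,k_r)-d(a_{s+1},k_r)\le1/(M-2)\le\tau .$$
Put $D_{r-1}=[a_s,a_{s+1}]$. For $i<j$ in $D_{r-1}$, two uses of (4) give
$$d(i,k_r)\le d(a_s,k_r)+3\tau\le d(a_{s+1},k_r)+4\tau\le d(j,k_r)+7\tau .$$
Since $k_1,\dots,k_{r-1}\in D_{r-1}$, the subchain satisfies (5). Relabel it $\mu_1,\dots,\mu_N$.

**Step 3: the exchange inequality.** Let $n\le3K$, and let $\Phi(y_1,\dots,y_n)=\|\sum\lambda_ly_l-\sum\lambda'_ly_l\|$ for probability vectors $\lambda,\lambda'$. We claim that for $i<j<k_2<\dots<k_n$,
$$\mathbb E\Phi(Y_j,Y_{k_2},\dots,Y_{k_n})\le\mathbb E\Phi(Y_i,Y_{k_2},\dots,Y_{k_n})+5\eta.\tag{6}$$
Put $R=R_{ij}$ and $(Z_1,\dots,Z_n)=(Y_i,Y_{k_2},\dots,Y_{k_n})$. For $j<k<k'$, (3) and (5) give
$$\mathbb E\|RY_i-RY_k\|\ge d(j,k)-2\tau\ge d(i,k)-9\tau,$$
$$\mathbb E\|RY_k-RY_{k'}\|\ge d(k,k')-2\tau .$$
So Lemma 5 applies to both $\lambda$ and $\lambda'$, and
$$\mathbb E\Phi(RZ_1,\dots,RZ_n)\le\mathbb E\Big\|R\Big(\sum\lambda_lZ_l\Big)-R\Big(\sum\lambda_l'Z_l\Big)\Big\|+4\eta\le\mathbb E\Phi(Z_1,\dots,Z_n)+\tau+4\eta .$$
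Now (6) follows from (3), since $(n+1)\tau\le\eta$.

**Step 4: finite substitutes for two cluster points.** Apply Lemma 2 with $b=4K$, $u_l=m(\mu_{2l-1})$ and $v_l=m(\mu_{2l})$. We obtain $I=I_1\cup\dots\cup I_{4K}$. Put $p=u_I$ and $q=v_I$.

Take independent random points $U_1,V_1,\dots,U_{2K},V_{2K}$ with the following laws:

* the law of $U_r$ is the average of the $\mu_{2l-1}$ over $l\in I_{2r-1}$;
* the law of $V_r$ is the average of the $\mu_{2l}$ over $l\in I_{2r}$.

In the order $U_1,V_1,U_2,V_2,\dots$, these variables use successive disjoint blocks of the chain. Lemma 2 gives
$$\frac1K\sum_{r=1}^{2K}\big(\|\mathbb EU_r-p\|+\|\mathbb EV_r-q\|\big)\le16t.\tag{7}$$
Define
$$P'=\frac1K\sum_{r=1}^KU_r,\qquad P=\frac1K\sum_{r=K+1}^{2K}U_r,\qquad Q=\frac1K\sum_{r=K+1}^{2K}V_r .$$
By Lemma 1, the choice of $K$, and (7),
$$\mathbb E\|P'-p\|\le17t,\qquad\mathbb E\|P-p\|\le17t,\qquad\mathbb E\|Q-q\|\le17t.\tag{8}$$

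**Step 5: exchanging the terms.** For $0\le r\le K$ put
$$F_r=\mathbb E\Big\|\frac rKQ+\frac1K\sum_{l=r+1}^KU_l-P\Big\| .$$
By (8), $F_0=\mathbb E\|P'-P\|\le34t$. Since the chain alternates,
$$F_K=\mathbb E\|Q-P\|\ge f(\mathbb EQ)-f(\mathbb EP)\ge\varepsilon .$$

Fix $1\le r\le K$ and put
$$H=\frac{r-1}KQ+\frac1K\sum_{l=r+1}^KU_l-P .$$
Then $F_{r-1}=\mathbb E\|U_r/K+H\|$ and $F_r=\mathbb E\|Q/K+H\|$.

The vector $U_r/K+H$ is a difference of two convex combinations involving at most $3K$ variables in total. The variable $U_r$ precedes $V_r$, which precedes every variable in $H$. Averaging (6) over the chain indices in the respective blocks therefore gives
$$\mathbb E\|V_r/K+H\|\le F_{r-1}+5\eta .$$
Since $V_r$ is independent of $H$, Jensen's inequality gives the same bound for $\mathbb E\|(\mathbb EV_r)/K+H\|$. Hence
$$F_r\le F_{r-1}+5\eta+\frac1K\big(\mathbb E\|Q-q\|+\|q-\mathbb EV_r\|\big).$$
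Sum over $r$ and use (7), (8) and $K\eta=t$:
$$80t=\varepsilon\le F_K\le34t+5t+17t+16t=72t .$$
This is a contradiction. ∎

The same estimates identify limits as fixed points. The next lemma is a form of the Browder–Bruck demiclosedness principle.

**Lemma 6.** Let $R:C\to C$ be $\tau$-nonexpansive. Suppose a net of measures satisfies $W(R\mu_\beta,\mu_\beta)\to0$ and $m(\mu_\beta)\to p$ weakly. Then $\|Rp-p\|\le\varepsilon$.

*Proof.* Suppose $W(R\mu,\mu)\le\tau$. Let $Z_1,\dots,Z_K$ be independent with law $\mu$, and let $\bar Z$ be their average. For $i\ne j$ we have $\mathbb E\|RZ_i-RZ_j\|\ge\mathbb E\|Z_i-Z_j\|-2\tau$. By Jensen's inequality and Lemmas 1 and 5,
$$\|R(m(\mu))-m(R\mu)\|\le\mathbb E\|R(m(\mu))-R\bar Z\|+\mathbb E\Big\|R\bar Z-\frac1K\sum RZ_i\Big\|\le t+\tau+2\eta .$$
Thus $\|R(m(\mu))-m(\mu)\|\le t+2\tau+2\eta\le5t$.

The set $\{m(\mu):W(R\mu,\mu)\le\tau\}$ is convex. The point $p$ lies in its weak closure, hence in its norm closure. Therefore $\|Rp-p\|\le5t+\tau\le\varepsilon$. ∎

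## 4. The convergence theorems

Whenever $\varepsilon$ has been chosen, $\tau$ and $L$ denote the corresponding constants of Section 3.

### Proof of Theorem A

Let $\mu_{n,k}$ be the law of $T^sx$ for $s$ uniform on the window $\{k,\dots,k+n-1\}$. Then $m(\mu_{n,k})=A_{n,k}$. A 1-Lipschitz function oscillates by at most $1$ on $C$, so
$$W(T^s\mu_{n,k},\mu_{n,k})=W(\mu_{n,k+s},\mu_{n,k})\le s/n.\tag{9}$$

**Claim.** Suppose that $k_i+n_i\le\tau n_{i+1}$ for $1\le i<L$, and that $T^s$ is $\tau$-nonexpansive for all $s\ge\min_ik_i$. Then the measures $\mu_i=\mu_{n_i,k_i}$, $1\le i\le L$, form a $\tau$-chain.

Take $R_{ij}=T^s$ with $s$ uniform on the $j$-th window. The law of $R_{ij}Y_i$ is the average of the measures $T^{s'}\mu_j$ over $s'$ in the $i$-th window. Both (i) and (ii) now follow from (9), which proves the claim.

Fix $f\in X^*$ with $\|f\|\le1$, and put
$$a_-=\liminf_n\inf_kf(A_{n,k}),\qquad a_+=\limsup_n\sup_kf(A_{n,k}).$$
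Suppose $a_-<a_+$, and choose $\alpha$ and $\varepsilon$ with $a_-<\alpha<\alpha+\varepsilon<a_+$. Choose $k_0$ such that $T^s$ is $\tau$-nonexpansive for all $s\ge k_0$. By (9), restricting to $k\ge k_0$ does not change $a_\pm$.

We can therefore choose $L$ windows successively as in the claim, with $f(A_{n_i,k_i})$ alternately below $\alpha$ and above $\alpha+\varepsilon$. This contradicts Proposition 4.

So $f(A_{n,k})$ converges, uniformly in $k$, to a limit independent of $k$. As $C$ is weakly compact, there is $p\in C$ with $A_{n,k}\to p$ weakly, uniformly in $k$.

For any $\varepsilon\in(0,1]$, Lemma 6 and (9) give $\|T^sp-p\|\le\varepsilon$ for all large $s$. Thus $T^sp\to p$, and continuity gives $Tp=p$.

The last assertion is Lorentz's Tauberian argument [16]. If $T^{k+1}x-T^kx\to0$ weakly, then $f(T^kx-A_{n,k})\to0$ as $k\to\infty$ for each fixed $n$. Hence
$$\limsup_k|f(T^kx-p)|\le\sup_k|f(A_{n,k}-p)|,$$
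and the right side tends to $0$ as $n\to\infty$. ∎

### Proof of Theorem B

(a) Let $p$ and $q$ be weak cluster points of the averages along two asymptotically invariant nets, possibly the same net. Suppose $p\ne q$. Choose $f$ of norm one, $\alpha$ and $\varepsilon$ with $f(p)<\alpha<\alpha+\varepsilon<f(q)$.

Choose $\lambda_1,\dots,\lambda_L$ alternately from the two nets, and let $\mu_j$ be the image of $\lambda_j$ under $s\mapsto T_sx$. We can arrange that $f(m(\mu_j))$ is alternately below $\alpha$ and above $\alpha+\varepsilon$, and that
$$\|s\lambda_j-\lambda_j\|_1+\|\lambda_js-\lambda_j\|_1\le\tau\qquad\text{for all }s\in\bigcup_{i<j}\operatorname{supp}\lambda_i .$$
Take $R_{ij}=T_s$ with $s$ distributed according to $\lambda_j$. The law of $R_{ij}Y_i$ is a convex combination of the images of $\lambda_js'$ for $s'\in\operatorname{supp}\lambda_i$, which gives (i). The measure $T_s\mu_k$ is the image of $s\lambda_k$, which gives (ii). This contradicts Proposition 4.

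Hence $p=q$. By weak compactness, the averages along every such net converge weakly to $p$. Lemma 6, applied for every $\varepsilon$, shows that each $T_s$ fixes $p$.

(b) For $r>0$, let $p_r$ be the limit given by Theorem A for the map $T_r$. Put $\omega(r)=\sup_{s\le r}\|T_sx-x\|$, so that $\omega(r)\to0$ as $r\to0$.

The integral mean differs by at most $\omega(r)+O(r/\theta)$, uniformly in $a$, from the mean $A_{\lfloor\theta/r\rfloor,\lfloor a/r\rfloor}$ of $T_r$. So for $\|f\|\le1$,
$$\limsup_{\theta\to\infty}\ \sup_a\Big|f\Big(\frac1\theta\int_a^{a+\theta}T_sx\,ds-p_r\Big)\Big|\le\omega(r).$$
It follows that $\|p_r-p_{r'}\|\le\omega(r)+\omega(r')$. Thus $p_r$ has a norm limit $p$ as $r\to0$, and the means converge weakly to $p$, uniformly in $a$. Since $T_s$ fixes $p_{s/n}$ for every $n$, it fixes $p$. ∎

### Proof of Theorem C

Suppose $(x_n)$ has two distinct weak cluster points. Then there are $f$ of norm one, $\alpha$ and $\varepsilon>0$ such that $f(x_n)<\alpha$ and $f(x_n)>\alpha+\varepsilon$ each hold infinitely often. Choose $n_1<\dots<n_L$ alternately of these two kinds, with
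$$\sum_{n\ge n_1}\|x_{n+1}-T_nx_n\|\le\tau,\qquad\sum_{k<n_j}\|T_kx_{n_{j+1}}-x_{n_{j+1}}\|\le\tau\quad(j<L).$$
Let $\mu_j$ be the point mass at $x_{n_j}$, and put $R_{ij}=T_{n_j-1}\cdots T_{n_i}$.

The first inequality gives (i). The second gives (ii), because nonexpansiveness implies
$$\|R_{ij}y-y\|\le\sum_{k=n_i}^{n_j-1}\|T_ky-y\| .$$
This contradicts Proposition 4. Hence $(x_n)$ converges weakly, and by Lemma 6 every $T_k$ fixes the limit.

(a) The map $T$ has a fixed point by Theorem A. Groetsch's theorem [9] says that, for a nonexpansive map with a fixed point in a uniformly convex space, $\sum c_n(1-c_n)=\infty$ implies $\|Tx_n-x_n\|\to0$. Apply the general statement with $T_n=(1-c_n)\mathrm{Id}+c_nT$.

(b) Let $z$ be a zero of $B$. The resolvents $\mathcal J_r=(\mathrm{Id}+rB)^{-1}$ are nonexpansive and fix $z$. So they preserve a closed ball $C$ about $z$ containing $x_0$, and $\|x_n-z\|$ is nonincreasing.

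Put $y_n=(x_n-x_{n+1})/r_n\in Bx_{n+1}$. By accretivity,
$$\|x_{n+1}-z\|\le\big\|x_{n+1}-z+\tfrac{r_n}2y_n\big\|=\big\|\tfrac{x_n+x_{n+1}}2-z\big\| .$$
Uniform convexity now gives $x_n-x_{n+1}\to0$.

Accretivity also gives $\|\mathcal J_rx_{n+1}-x_{n+1}\|\le r\|y_n\|$ for every $r>0$. Taking $r=r_{n+1}$ shows that $\|y_n\|$ is nonincreasing. Since $\limsup r_n>0$, we get $y_n\to0$. So the general statement applies with $T_n=\mathcal J_{r_n}$, whose fixed points are the zeros of $B$. ∎

## 5. Fluctuations: proof of Theorem D

### Part (a)

Put $s=\lceil\varepsilon^{-1}\ln(1/\tau)\rceil$. We show that if $f(A_n)$ has $J$ fluctuations $(a_l,b_l)$ of size $2\varepsilon$, then
$$J<L(s+1)/\varepsilon.\tag{10}$$
Applying this with $\varepsilon/2$ gives the required bound.

Suppose (10) fails. The values $f(A_n)$ lie in an interval $[\alpha_0,\alpha_0+1]$. This interval contains at most $1/\varepsilon$ full cells of the grid $\alpha_0+\varepsilon\mathbb Z$, and each fluctuation crosses one of them. So at least $L(s+1)$ fluctuations cross the same cell $[\alpha,\alpha+\varepsilon]$. Keep every $(s+1)$-th of these, until $L$ have been kept.

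For $a<b$ we have $\|A_b-A_a\|\le1-a/b$. Each fluctuation therefore satisfies $a_l\le e^{-\varepsilon}b_l$, as in [1].

From the $i$-th kept fluctuation choose an endpoint $n_i$, with $f(A_{n_i})\le\alpha$ for odd $i$ and $f(A_{n_i})\ge\alpha+\varepsilon$ for even $i$. At least $s$ fluctuations lie between $n_i$ and $n_{i+1}$, so
$$n_i\le e^{-\varepsilon s}n_{i+1}\le\tau n_{i+1}.$$
By the claim in Section 4, the measures $\mu_{n_i,0}$ form a $\tau$-chain. This contradicts Proposition 4 and proves (10).

If $\delta$ is a constant multiple of a power, then $K$ and $h$ are polynomially bounded in $1/\varepsilon$. Both $\ln(1/\tau)$ and $N$ are then at most $\exp(c\,\varepsilon^{-c})$. So (10) gives the doubly exponential bound.

### Part (b): the upper bound

Put $x_s=T^sx$ and
$$\varphi_n(s)=\frac1n\sum_{r=0}^{n-1}\|x_s-x_r\|^2\in[0,1].$$
Nonexpansiveness gives $\varphi_n(s+1)\le\varphi_n(s)+1/n$. On $\{0,\dots,n-1\}$ the positive increments of $\varphi_n$ thus sum to at most $1$, so its total variation there is at most $3$. Consequently
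$$\psi_n(k)=\frac1k\sum_{s=0}^{k-1}\varphi_n(s)=\int_0^1\varphi_n(\lfloor k\theta\rfloor)\,d\theta$$
has total variation at most $3$ on $\{1,\dots,n\}$.

Expanding the squares gives $\psi_n(k)=w_k+w_n-2\langle A_k,A_n\rangle$, where $w_n=\frac1n\sum_{r<n}\|x_r\|^2$. Put $v_l=A_{b_l}-A_{a_l}$. Then
$$2\langle v_i,v_l\rangle=\big[\psi_{a_l}(b_i)-\psi_{a_l}(a_i)\big]-\big[\psi_{b_l}(b_i)-\psi_{b_l}(a_i)\big].$$
Since $b_i\le a_l$ for $i<l$, we obtain $\sum_{i<l}|\langle v_i,v_l\rangle|\le3$ for every $l$. Choosing each sign to be that of $f(v_l)$,
$$(J\varepsilon)^2\le\Big\|\sum_{l=1}^J\pm v_l\Big\|^2\le J+6J .$$
Hence $J\le7\varepsilon^{-2}$.

### Part (b): the lower bound

Let $e,e_0,e_1,\dots$ be orthonormal, and put $\rho=(2J+1)^{-1/2}$. Let $j(n)$ be the number of $l\in\{1,\dots,J\}$ with $4^l\le n$, and let $\theta_n\in\{0,1\}$ be the parity of $j(n)$. Define
$$x_n=\rho\big(\theta_ne+\sqrt{J-j(n)}\,e_n\big).$$
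For $n\ne k$,
$$\rho^{-2}\|x_n-x_k\|^2=(\theta_n-\theta_k)^2+2J-j(n)-j(k)\le2J+1 .$$
Replace $(n,k)$ by $(n+1,k+1)$. If neither value of $j$ changes, this expression is unchanged. Otherwise its first term increases by at most $1$ and the rest decreases by at least $1$. So $x_n\mapsto x_{n+1}$ is well defined and nonexpansive.

Extend this map to the whole space by Kirszbraun's theorem, and compose with the metric projection onto $C=\overline{\operatorname{conv}}\{x_n\}$. We obtain a nonexpansive $T:C\to C$ with $T^nx_0=x_n$, and $\operatorname{diam}C\le1$.

For $0\le l\le J$, at least three quarters of the indices $n<4^{l+1}$ have $j(n)=l$. Hence $\langle A_{4^{l+1}},e\rangle$ is at most $\rho/4$ for even $l$ and at least $3\rho/4$ for odd $l$. This gives $J$ fluctuations of size $\varepsilon=\rho/2$, and $\varepsilon^{-2}=8J+4$. ∎

## References

1. J. Avigad, J. Rute, *Oscillation and the mean ergodic theorem for uniformly convex Banach spaces*, arXiv:1203.4124.
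2. J.-B. Baillon, *Un théorème de type ergodique pour les contractions non linéaires dans un espace de Hilbert*, C. R. Acad. Sci. Paris 280 (1975), A1511–A1514.
3. M. Bravo, R. Cominetti, M. Pavez-Signé, *Rates of convergence for inexact Krasnosel'skii–Mann iterations in Banach spaces*, arXiv:1705.09340.
4. R. E. Bruck, *A simple proof of the mean ergodic theorem for nonlinear contractions in Banach spaces*, Israel J. Math. 32 (1979), 107–116.
5. R. E. Bruck, *On the convex approximation property and the asymptotic behavior of nonlinear contractions in Banach spaces*, Israel J. Math. 38 (1981), 304–314.
6. M. M. Day, *Amenable semigroups*, Illinois J. Math. 1 (1957), 509–544.
7. A. Freund, U. Kohlenbach, *Bounds for a nonlinear ergodic theorem for Banach spaces*, arXiv:2108.08555.
8. J. García Falset, W. Kaczor, T. Kuczumow, S. Reich, *Weak convergence theorems for asymptotically nonexpansive mappings and semigroups*, Nonlinear Anal. 43 (2001), 377–401.
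9. C. W. Groetsch, *A note on segmenting Mann iterates*, J. Math. Anal. Appl. 40 (1972), 369–372.
10. N. Hirano, *Nonlinear ergodic theorems and weak convergence theorems*, J. Math. Soc. Japan 34 (1982), 35–46.
11. R. L. Jones, I. V. Ostrovskii, J. M. Rosenblatt, *Square functions in ergodic theory*, Ergodic Theory Dynam. Systems 16 (1996), 267–305.
12. W. Kaczor, T. Kuczumow, S. Reich, *A mean ergodic theorem for mappings which are asymptotically nonexpansive in the intermediate sense*, Nonlinear Anal. 47 (2001), 2731–2742.
13. U. Kohlenbach, *A uniform quantitative form of sequential weak compactness and Baillon's nonlinear ergodic theorem*, Commun. Contemp. Math. 14 (2012).
14. U. Kohlenbach, L. Leuştean, *Effective metastability of Halpern iterates in CAT(0) spaces*, Adv. Math. 231 (2012), 2526–2556.
15. A. T. Lau, N. Shioji, W. Takahashi, *Existence of nonexpansive retractions for amenable semigroups of nonexpansive mappings and nonlinear ergodic theorems in Banach spaces*, J. Funct. Anal. 161 (1999), 62–75.
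16. G. G. Lorentz, *A contribution to the theory of divergent sequences*, Acta Math. 80 (1948), 167–190.
17. Z. Opial, *Weak convergence of the sequence of successive approximations for nonexpansive mappings*, Bull. Amer. Math. Soc. 73 (1967), 591–597.
18. S. Reich, *Weak convergence theorems for nonexpansive mappings in Banach spaces*, J. Math. Anal. Appl. 67 (1979), 274–276.
19. K.-K. Tan, H.-K. Xu, *The nonlinear ergodic theorem for asymptotically nonexpansive mappings in Banach spaces*, Proc. Amer. Math. Soc. 114 (1992), 399–404.
20. T. P. Wihler, *Weakly convergent fixed point iterations for weakly sequentially non-expansive mappings*, arXiv:2604.20471.
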